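\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Div}{\mathop{\rm div}}
\newcommand{\diag}{\mathop{\rm diag}}

\title{Limit Profile for the Mixing of a Point Source in the Smooth Kraichnan Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

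\begin{abstract}
A passive scalar is released from a point in a smooth incompressible white-in-time flow on the torus of dimension $d\ge3$. We show that, for small diffusivity $\kappa$, its total variation distance to equilibrium falls from $1$ to $0$ in a window of exact order $|\log\kappa|^{1/2}$, and we find the scaling limit in this window. The limit is a random function. Its mean is a Gaussian tail if $d$ is even. If $d$ is odd, it is the tail of the sum of a Gaussian and a Maxwell random variable. We also show that linearization along a trajectory gives the concentration, with vanishing relative error, almost up to the mixing time.
\end{abstract}

\section{Introduction}

The mixing of a weakly diffusing substance by a chaotic incompressible flow is a classical subject, see the survey~\cite{FGV}. A standard model for it is the smooth Kraichnan model~\cite{Kr}, where the velocity is Gaussian and white in time. For this model~\cite{GY}, and for stochastic Navier--Stokes velocities~\cite{BBP}, a scalar with diffusivity $\kappa$ is known to dissipate in a time of order $|\log\kappa|$. These results do not describe the transition to the mixed state. Simulations of related systems~\cite{LW},\cite{WC} suggest that it is abrupt, as in the cutoff phenomenon for Markov chains~\cite{Di}, which raises the question of its width and shape. There are sharp results on the dissipation time of linear toral automorphisms~\cite{FWo} and on the profile for dynamics with a globally attracting equilibrium~\cite{BJ}. We have not found the width or the shape in the literature for any nonlinear chaotic incompressible flow.

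In this paper we determine both for a point source in dimension $d\ge3$. The transition is located where the usual entropy count places it, and the analogy with random walks on random graphs~\cite{LS},\cite{BCS} suggests a deterministic Gaussian profile. This is wrong in two ways. The profile is random, because all molecules are stretched alike for a positive fraction of the time. In odd dimensions, including $d=3$, even its mean is not Gaussian, because one Lyapunov exponent vanishes.

On bounded time intervals, a diffusion with small noise is close to its Gaussian linearization, see~\cite[Chapter 2]{FW} and~\cite[Lemma 5]{AB}. Physicists follow the resulting Gaussian blob for long times. In particular, the picture of axes that are stretched by the flow and cannot shrink below the diffusive scale is due to work such as~\cite{BF}. The true cloud, however, starts to fold long before it is mixed. We show that the linearization remains accurate for paths conditioned to have the same endpoint, and that these paths determine the concentration until the blob has volume of order one.

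Section~\ref{sec:main} contains the model and the main theorem. In Section~\ref{sec:blob} we state the result on the concentration and deduce it from four lemmas. The main theorem is proved in Section~\ref{sec:proof}, and the four lemmas in Section~\ref{sec:aux}.

\section{Main result}\label{sec:main}

Let $d\ge3$ and $\T^d=\R^d/\Z^d$. We identify differences of points of $\T^d$ with their shortest representatives in $\R^d$. Let $U$ be a centered Gaussian vector field with $\E\, U(t,x)U(s,y)^T=(t\wedge s)\,\Cc(x-y)$, where
\[
\Cc(r)=\sum_{w\in\Z^d\setminus\{0\}}c_wP_w\cos(2\pi w\cdot r)
\]
and $P_w$ is the orthogonal projection onto $w^\perp$. We assume that the numbers $c_w=c_{-w}$ are positive and decay faster than any power of $|w|$, and that
\begin{equation}\label{eq:iso}
-\partial_k\partial_l\Cc^{ij}(0)=\frac1d\bigl((d+1)\delta_{ij}\delta_{kl}-\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}\bigr).
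\end{equation}
Up to a factor that fixes the unit of time, this says that the velocity gradient at a point is isotropic. If $c_w$ is invariant under signed permutations of coordinates, isotropy is the single relation $\sum c_w(w_1^4-3w_1^2w_2^2)/|w|^2=0$, so there are many examples. The Lyapunov exponents (see~\cite{LJ},\cite{BH}) and the sum of the positive ones are
\[
\lambda_i=\frac{d+1-2i}{2},\quad 1\le i\le d,\qquad h=\frac12\Bigl\lfloor\frac{d^2}4\Bigr\rfloor.
\]

We fix $x\in\T^d$. The position of a molecule solves
\begin{equation}\label{eq:sde}
dX_t=U(dt,X_t)+\eps\, dB_t,\qquad X_0=x,
\end{equation}
where $B$ is a standard Wiener process independent of $U$. The It\^o and Stratonovich forms of this equation agree. We write $\Pp$ for the joint law of $U$ and $B$, and $\Q$ for the conditional law given $U$. The density $\theta_t$ of $X_t$ under $\Q$ solves the advection--diffusion equation
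\[
d\theta+\nabla\theta\cdot\circ\, dU=\kappa\Delta\theta\,dt,\qquad\theta_0=\delta_x,\qquad\kappa=\eps^2/2.
\]
We study the nonincreasing random function
\[
D_\eps(t)=\frac12\int_{\T^d}|\theta_t(y)-1|\,dy
\]
at the times $t_\eps(a)$, $a\in\R$, given by
\[
L=\log\frac1\eps,\qquad t_*=\frac{dL}h,\qquad t_\eps(a)=t_*+\frac{a\sqrt{t_*}}h.
\]

To describe the limit, let $\Hh=\{z\in\R^d:\sum z^i=0\}$, let $\Pi$ be the orthogonal projection onto $\Hh$, and put $s_0=h/(d\lambda_1)\le1/3$. For a continuous path $z:[0,1]\to\Hh$ we set
\[
F(z)=\sum_{i\le d/2}z^i(1)+\one_{\{d\text{ odd}\}}\max_{0\le s\le1}\bigl(z^{(d+1)/2}(1)-z^{(d+1)/2}(s)\bigr).
\]
Given a symmetric operator $\Lambda$ on $\Hh$ with $0\le\Lambda\le\Pi$, let $W^{\rm f}$ and $W^{\rm m}$ be independent continuous centered Gaussian processes with independent increments and covariances
\[
(s\wedge s_0)\Pi+(s-s_0)_+\Lambda\qquad\text{and}\qquad(s-s_0)_+(\Pi-\Lambda)
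\]
at time $s$. They represent the randomness of the flow and of the molecule. We define
\[
\Dc(a)=\Pp\bigl\{F(W^{\rm f}+W^{\rm m})<-a\ \big|\ W^{\rm f}\bigr\}.
\]
Finally, let $\Nc$ be standard Gaussian, let $\mathcal M$ be the length of an independent standard Gaussian vector in $\R^3$, and put
\[
\Xi=\begin{cases}\dfrac{\sqrt d}2\,\Nc,&d\text{ even},\\[2mm]
\dfrac{\sqrt{d-1}}2\Bigl(\Nc+\dfrac{\mathcal M}{\sqrt d}\Bigr),&d\text{ odd}.\end{cases}
\]

\begin{theorem}\label{thm:main}
There is $\Lambda\ge0$, depending only on $\Cc$, with $\Pi-\Lambda$ positive definite on $\Hh$, such that
\[
\bigl(D_\eps(t_\eps(a))\bigr)_{a\in\R}\to\bigl(\Dc(a)\bigr)_{a\in\R},\qquad\eps\to0,
\]
in the sense of finite-dimensional distributions. Almost surely $\Dc$ is continuous and decreases strictly from $1$ to $0$. For each $a$ the law of $\Dc(a)$ has no atoms, and
\[
\lim_{\eps\to0}\E D_\eps(t_\eps(a))=\E\Dc(a)=\Pp\{\Xi<-a\}.
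\]
\end{theorem}

\begin{remark}\rm
For $d=3$ the exponents are $1,0,-1$, and
\[
\E D_\eps\bigl(3L+a\sqrt{3L}\bigr)\to\Pp\Bigl\{\frac{\Nc}{\sqrt2}+\frac{\mathcal M}{\sqrt6}<-a\Bigr\}.
\]
The limit law has positive mean and positive third cumulant. Thus the neutral direction advances mixing by a time of order $\sqrt L$.
\end{remark}

\begin{remark}\rm
Let $T_\eps(u)=\inf\{t:D_\eps(t)\le u\}$ for $0<u<1$. By monotonicity, $h(T_\eps(u)-t_*)/\sqrt{t_*}$ converges in distribution to $\Dc^{-1}(u)$. For even $d$ we have $\Dc(a)=\Phi(-(a+\sigma_1\Nc)/\sigma_2)$, where $\Phi$ is the standard Gaussian distribution function, $\sigma_1,\sigma_2>0$, and $\sigma_1^2+\sigma_2^2=d/4$.
\end{remark}

\begin{remark}\rm
The source $x$ does not depend on $U$, and we make no claim about the worst source for a given flow. The proof uses $t_*>2L/\lambda_1$, which fails for $d=2$. The operator $\Lambda$ is obtained as an ergodic average and is not explicit, but the mean profile does not depend on it.
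\end{remark}

\section{Concentration along a trajectory}\label{sec:blob}

From now on $\eps$ is small and $n\le2t_*$ is a positive integer. Positive constants $C,c$ may change from line to line. They do not depend on $\eps$, $n$, or the realization.

Let $\varphi_{s,t}$ be the flow of~\eqref{eq:sde} with $\eps=0$. By~\cite[Chapter 4]{Ku}, it consists of smooth volume-preserving diffeomorphisms, and the i.i.d.\ variables $K_k=\sup_{k-1\le t\le k}\|\nabla\varphi_{k-1,t}\|_{C^2}$ have all moments. We put $f_k=\varphi_{k-1,k}$ and
\[
\Gamma_k(y)=\int_{k-1}^k(\nabla\varphi_{s,k}\nabla\varphi_{s,k}^T)(\varphi_{k-1,s}(y))\,ds.
\]
If $K_k\le L$, then $\Gamma_k^{\pm1}$ and their first derivatives are bounded by $L^C$.

To a \emph{path} $\mathbf x=(x_0,\dots,x_n)$ with $x_0=x$ we attach
\begin{gather*}
A_k=\nabla f_k(x_{k-1}),\qquad\Gamma_k=\Gamma_k(x_{k-1}),\qquad\zeta_k=\eps^{-1}\Gamma_k^{-1/2}(x_k-f_k(x_{k-1})),\\
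A_{k,l}=A_l\cdots A_{k+1},\qquad\Sigma_{k,l}=\sum_{j=k+1}^lA_{j,l}\Gamma_jA_{j,l}^T,\qquad S_{k,l}=\frac12\log\det\Sigma_{k,l}.
\end{gather*}
We write $\Sigma_n=\Sigma_{0,n}$, $S_n=S_{0,n}$, and
\[
\chi_n^2=\Bigl|\Sigma_n^{-1/2}\sum_{k=1}^nA_{k,n}\Gamma_k^{1/2}\zeta_k\Bigr|^2,\qquad
\Gc_n=(2\pi\eps^2)^{-d/2}e^{-S_n-\chi_n^2/2}.
\]
Thus $\eps^2\Sigma_n$ is the covariance of the linearized blob and $\Gc_n$ is its density at the position of the molecule. Unless another path is specified, these objects refer to $(X_0,\dots,X_n)$. In that case the pairs $(A_k,\Gamma_k)$ are i.i.d.\ under $\Pp$, because $U$ is homogeneous and $X_{k-1}$ is independent of the later increments of $U$.

\begin{theorem}\label{thm:blob}
Let $\gamma\in(0,1/2)$ and $\gamma t_*\le n\le(1-\gamma)t_*$. As $\eps\to0$, $\theta_n(X_n)/\Gc_n\to1$ in probability, and
\[
\frac{dL-hn-\log\theta_n(X_n)}{\sqrt n}\to\Xi\quad\text{in distribution}.
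\]
\end{theorem}

The proof rests on four lemmas, which are proved in Section~\ref{sec:aux}. Let $p_k(x_{k-1},x_k)$ be the transition density of $X$ from time $k-1$ to time $k$ under $\Q$, and let
\[
q_k(x_{k-1},x_k)=(2\pi\eps^2)^{-d/2}(\det\Gamma_k)^{-1/2}e^{-|\zeta_k|^2/2}\,\one_{\{|\zeta_k|\le L\}}.
\]

\begin{lemma}\label{lem:step}
The kernel $p_k$ is continuous and doubly stochastic. If $K_k\le L$, then $\|p_k(y,\cdot)-q_k(y,\cdot)\|_{L^1}\le\eps L^C$ for all $y$.
\end{lemma}

We factor $A_{0,k}$ into an orthogonal matrix $O_k$ times an upper triangular matrix with diagonal $(e^{Z_k^1},\dots,e^{Z_k^d})$, and put
\[
Y^i_k=Z_k^1+\dots+Z_k^i,\qquad N_i(k,l)=\log\|{\wedge^i}A_{k,l}\|.
\]
Given $U$, a path is called \emph{regular} if, for all $i\le d$ and all admissible $k\le l\le n$,
\begin{itemize}
\item[(R1)] $K_k\le L$;
\item[(R2)] $0<p_k(x_{k-1},x_k)\le(1+\sqrt\eps)\,q_k(x_{k-1},x_k)$, so in particular $|\zeta_k|\le L$;
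\item[(R3)] $0\le N_i(k,l)-(Y_l^i-Y_k^i)\le C_0\log L$;
\item[(R4)] $|Z_l^i-Z_k^i-\lambda_i(l-k)|\le L^{2/3}$.
\end{itemize}
Here $C_0$ is a large constant. For $t\in[k-1,k)$ we set $\bar X_t=\varphi_{k-1,t}(X_{k-1})$ and $A_{0,t}=\nabla\varphi_{k-1,t}(X_{k-1})A_{0,k-1}$. This extends $A$, $O$, $Z$ to real times.

\begin{lemma}\label{lem:stretch}
{\rm(a)} Under $\Pp$, $Z$ is a Brownian motion with drift $\lambda=(\lambda_i)$ and covariance $\Pi$, and $dZ_t^i=\lambda_i\,dt+\langle O_te_i,\nabla U(dt,\bar X_t)O_te_i\rangle$.

{\rm(b)} There is a singular value decomposition $A_{k,l}=\Oc'\diag(\sigma_1,\dots,\sigma_d)\Oc$, with $\sigma_1\ge\dots\ge\sigma_d$, in which $\Oc$ is Haar distributed and independent of $O_k$. Each upper left minor of a Haar matrix is smaller than $u$ in absolute value with probability at most $Cu^c$.

{\rm(c)} With probability tending to $1$, $X$ is regular. The law of $\chi_n^2$ converges to the chi-square law with $d$ degrees of freedom.

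{\rm(d)} On a regular path, for all $0\le k<l\le n$,
\[
S_{k,l}=\sum_{i=1}^d\max_{k\le j\le l}(Z_l^i-Z_j^i)+O(\log L)=h(l-k)+O(L^{2/3}).
\]
\end{lemma}

For $\eta\in(0,1)$, let $I_\eta(\mathbf x)$ be the integral of $\prod_kq_k(x'_{k-1},x'_k)$ over all paths $\mathbf x'$ with $x'_0=x_0$, $x'_n=x_n$ and $\max_k|x_k'-x_k|\le\eps^\eta$.

\begin{lemma}\label{lem:laplace}
Fix $\eta$. Uniformly over regular paths, $I_\eta\le(1+o(1))\Gc_n$. If also $\chi_n^2\le L$, then $I_\eta\ge(1-o(1))\Gc_n$.
\end{lemma}

The last lemma concerns two molecules $X,X'$ that are independent given $U$. Under $\Pp$, the difference $R=X'-X$ is a diffusion with the symmetric generator
\[
\Lc=\Div\bigl((\Cc(0)-\Cc(r)+\eps^2I)\nabla\bigr).
\]
Let $g_t(r,r')$ be its transition density.

\begin{lemma}\label{lem:pair}
{\rm(a)} For $t\ge1$, $g_t(r,r')\le C|r|^{-d}$.

{\rm(b)} The spectral gap of $\Lc$ in $L^2(\T^d)$ is at least $c$, and for $t\ge2$,
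\[
|g_t(r,r')-1|\le Ce^{-ct}|r|^{-d/2}|r'|^{-d/2}.
\]

{\rm(c)} For every $\gamma>0$ there are $\delta,c_0>0$ such that, if $R_0=0$,
\[
\Pp\{|R_k|<\delta\text{ for all integers }k\le(1+\gamma)L/\lambda_1\}\le\eps^{c_0}.
\]
\end{lemma}

We will use $g$ at the particular point $r'=0$, so we note the following. The function $\E\int p_1(0,y)p_1(r,y+r')\,dy$ equals $g_1(r,r')$ for a.e.\ $r'$. By Fatou's lemma it is at most $g_1(r,r')$ for every $r'$. Both have integral $1$ in $r$, so for every $r'$ they agree for a.e.\ $r$.

\begin{proof}[Proof of Theorem~\ref{thm:blob}]
Let $q^{(n)}$ be the result of applying the kernels $q_1,\dots,q_n$ to $\delta_x$. On (R1), Lemma~\ref{lem:step} gives $\|\theta_n-q^{(n)}\|_{L^1}\le n\eps L^C$. Since $X_n$ has density $\theta_n$, it follows that $q^{(n)}(X_n)/\theta_n(X_n)\to1$ in probability. Lemmas~\ref{lem:stretch}(c) and~\ref{lem:laplace} now give, for all $n\le2t_*$,
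\begin{equation}\label{eq:lower}
\theta_n(X_n)\ge(1-o_\Pp(1))\,\Gc_n.
\end{equation}

For an event $G$ depending on $U$ and the path, we write
\[
\theta^G(y)=\int\one_G\prod_{k=1}^np_k(x_{k-1},x_k)\,dx_1\cdots dx_{n-1},\qquad x_n=y.
\]
Take for $G$ the event of regularity. Then $\E[1-\theta^G(X_n)/\theta_n(X_n)]=\Pp(G^c)\to0$, so it is enough to bound $\theta^G(X_n)$ from above. If $X$ is regular, the paths that stay within $\eps^\eta$ of $X$ contribute at most $(1+\sqrt\eps)^nI_\eta\le(1+o(1))\Gc_n$. The expected contribution of the other paths is at most $C\eps^{-\eta d}$: stop at the first $k<n$ with $|R_k|>\eps^\eta$ and apply Lemma~\ref{lem:pair}(a). By Lemma~\ref{lem:stretch}(c),(d), $\Gc_n\ge\eps^{-\gamma d/2}$ with probability tending to $1$. The choice $\eta=\gamma/4$ proves the first assertion.

Next we use Lemma~\ref{lem:stretch}(d) with $k=0$, $l=n$. The $i$-th maximum is $Z_n^i+O_\Pp(1)$ if $\lambda_i>0$, and $O_\Pp(1)$ if $\lambda_i<0$. Hence, whenever $n$ is of order $L$,
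\begin{equation}\label{eq:SF}
\frac{S_n-hn}{\sqrt n}=F(Z^{[n]})+o_\Pp(1),\qquad Z^{[n]}(s)=\frac{Z_{sn}-\lambda sn}{\sqrt n}.
\end{equation}
Here $W=Z^{[n]}$ is a Brownian motion with covariance $\Pi$, and it remains to check that $F(W)$ has the law of $\Xi$. For even $d$,
\[
F(W)=\frac12\Bigl(\sum_{i\le d/2}W^i(1)-\sum_{i>d/2}W^i(1)\Bigr),
\]
which is Gaussian with variance $d/4$. For odd $d$, put $i_0=(d+1)/2$ and $\beta(s)=W^{i_0}(1)-W^{i_0}(1-s)$. Since $\sum W^i=0$,
\[
F(W)=\frac12\Bigl(\sum_{i<i_0}W^i(1)-\sum_{i>i_0}W^i(1)\Bigr)+\frac12\Bigl(2\max_{s\le1}\beta(s)-\beta(1)\Bigr).
\]
The first term is Gaussian with variance $(d-1)/4$ and is independent of $\beta$, a Brownian motion with variance $(d-1)/d$. By Pitman's theorem~\cite{Pi}, twice the running maximum of a standard Brownian motion minus its current value is a three-dimensional Bessel process. This gives the law of $\Xi$.
\end{proof}

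\section{Proof of the main result}\label{sec:proof}

The blob has volume about $\eps^de^{S_n}$. We first show that the unmixed mass is the mass of those molecules whose blob has volume less than one. We then find the conditional law of $S_n$ given the flow by following several molecules at once.

\begin{lemma}\label{lem:reduce}
If $n=t_*+O(\sqrt L)$, then $\E\bigl|D_\eps(n)-\Q\{S_n<dL\}\bigr|\to0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:SF}, and since $\Xi$ has a density,
\begin{equation}\label{eq:anti}
\Pp\{|S_n-dL|\le L^{1/4}\}\to0.
\end{equation}
We have $D_\eps(n)=\int(\theta_n-1)_+\,dy$, which is the $\Q$-expectation of $(1-1/\theta_n(X_n))_+$. By~\eqref{eq:lower}, $\theta_n(X_n)\to\infty$ in probability on $\{S_n\le dL-L^{1/4}\}$. Therefore $D_\eps(n)\ge\Q\{S_n<dL\}-o_\Pp(1)$.

For the opposite bound, let $G$ be the event that the path is regular and $S_n\ge dL+L^{1/4}$. We will construct a random function $\bar\theta$ with $0\le\bar\theta\le1$ and
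\begin{equation}\label{eq:L2}
\E\int(\theta^G-\bar\theta)^2\,dy\to0.
\end{equation}
This is enough, since then $D_\eps(n)\le\Q(G^c)+\|\theta^G-\bar\theta\|_{L^2}$.

\emph{Step 1: construction of $\bar\theta$.} Put $m=\lfloor n/2\rfloor$, $\ell=\lceil\log L\rceil$, $m'=m+\ell$. Define
\[
\hat Y_k^i=N_i(0,k\wedge m)+N_i(m',k\vee m'),\qquad\hat Z^i=\hat Y^i-\hat Y^{i-1},\qquad
\hat S=\sum_i\max_{k\le n}(\hat Z_n^i-\hat Z_k^i),
\]
with $\hat Y^0=0$. The event $G_0=\{\hat S\ge dL\}$ depends only on $\fa=(A_1,\dots,A_m)$ and $\fb=(A_{m'+1},\dots,A_n)$. On a regular path, (R1), (R3) and Lemma~\ref{lem:stretch}(d) give $|\hat S-S_n|\le C\log^2L$. Hence $G\subset G_0$, and $\Pp(G_0\setminus G)\to0$ by~\eqref{eq:anti}.

Let $\mu$ be the law of $\fa$ under $\Q$. As the kernels are doubly stochastic,
\[
\nu_y=\prod_{k>m'}p_k(x_{k-1},x_k)\,dx_{m'}\cdots dx_{n-1},\qquad x_n=y,
\]
is a probability measure. We use the same symbol for its images and put
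\[
\bar\theta(y)=\iint\one_{G_0}(\fa,\fb)\,\mu(d\fa)\,\nu_y(d\fb)\in[0,1].
\]
By homogeneity, the measure $\int\E[\nu_y(dx_{m'},d\fb)\,\nu_y(d\fb')]\,dy$ is invariant under translations of $x_{m'}$. It is thus the product of $dx_{m'}$ and its $(\fb,\fb')$-marginal. The increments of $U$ before and after $m'$ are independent, so $\E\int\theta^{G_0}\bar\theta=\E\int\bar\theta^2$. Consequently,
\[
\E\int\theta^G\bar\theta\ge\E\int\bar\theta^2-\Pp(G_0\setminus G),
\]
and~\eqref{eq:L2} will follow from
\begin{equation}\label{eq:second}
\E\int(\theta^G)^2\le\E\int\bar\theta^2+o(1).
\end{equation}

\emph{Step 2: pairs of paths.} The left side of~\eqref{eq:second} is an integral over pairs of paths with common endpoints. Put $r_k=x_k'-x_k$. Let $\alpha^+$ be the law of $(r_0,\dots,r_m,\fa,\fa')$ for two molecules under $\Pp$. Let $\alpha^-$ be the law of $(r_n,\dots,r_{m'},\fb,\fb')$ under $\int\E[\nu_y\otimes\nu_y]\,dy$. By homogeneity and the symmetry of $g_1$, under either law the differences, in the order listed, form a Markov chain with kernel $g_1$ started at $0$. Independence of the three time intervals and homogeneity give
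\begin{align}
\E\int(\theta^{G_0})^2&=\iint g_\ell(r_m,r_{m'})\,\one_{G_0}(\fa,\fb)\one_{G_0}(\fa',\fb')\,d\alpha^+d\alpha^-,\label{eq:pairs}\\
\E\int\bar\theta^2&=\iint\one_{G_0}(\fa,\fb)\one_{G_0}(\fa',\fb')\,d\alpha^+d\alpha^-.\notag
\end{align}
Formula~\eqref{eq:pairs} remains valid when both sides are restricted by conditions on the differences $r_k$ with $k<m$ or $k>m'$.

Take $\delta,c_0$ from Lemma~\ref{lem:pair}(c) with $\gamma=1/3$, and let $\eta=\min(c_0,1)/(2d)$. We say that the first half of the pair has type I if $\max_{k<m}|r_k|\ge\delta$, type III if $\max_{k<m}|r_k|<\eps^\eta$, and type II otherwise. The type of the second half is defined in the same way from $\max_{k>m'}|r_k|$. Since $t_*\ge3L/\lambda_1$, Lemma~\ref{lem:pair} shows that under $\alpha^+$:
\begin{itemize}
\item types II and III have total mass at most $\eps^{c_0}$;
\item on type I, $r_m$ has density at most $C$;
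\item on types I and II together, $r_m$ has density at most $C\eps^{-\eta d}$.
\end{itemize}
The same holds for $r_{m'}$ under $\alpha^-$.

If both halves have type I, we replace $G$ by $G_0$ and use Lemma~\ref{lem:pair}(b). As $|r|^{-d/2}$ is integrable, these pairs contribute at most $\E\int\bar\theta^2+Ce^{-c\ell}$.

If one half has type I or II and the other has type II or III, we drop the indicators in~\eqref{eq:pairs}. The kernel $g_\ell$ is doubly stochastic, so the contribution is at most $C\eps^{c_0-\eta d}\to0$.

In the remaining case both halves have type III, and we keep the event $G$. For two regular paths $|r_k|\le L^C(|r_{k-1}|+\eps)$. Hence $|r_k|\le\eps^{\eta/2}$ for all $k\le n$, including $m\le k\le m'$. By (R2) and Lemma~\ref{lem:laplace}, these pairs contribute at most
\[
(1+\sqrt\eps)^n\,\E[\one_GI_{\eta/2}]\le C\,\E[\one_G\,\eps^{-d}e^{-S_n}]\le Ce^{-L^{1/4}}.
\]
This proves~\eqref{eq:second}.
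\end{proof}

\begin{lemma}\label{lem:cov}
Let $Z,Z'$ correspond to two molecules started at $x$ that are independent given $U$. There is a symmetric $\Lambda\ge0$, with $\Pi-\Lambda$ positive definite on $\Hh$, such that for $0\le s\le2$
\[
t_*^{-1}\langle Z,Z'\rangle_{st_*}\to(s\wedge s_0)\Pi+(s-s_0)_+\Lambda\quad\text{in probability}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:stretch}(a), the increment of $\langle Z,Z'\rangle$ over $[k,k+1]$ is
\[
\Delta_k=\int_k^{k+1}\Psi(\bar X_t'-\bar X_t,O_t,O_t')\,dt.
\]
The matrix function $\Psi$ is continuous, $\Psi(0,O,O)=\Pi$, and $\Psi$ depends on each frame only through its flag, that is, through the spans of its first $i$ columns.

\emph{Step 1: the frames forget the past.} For integers $k\ge b$, define $\Delta_k^b$ by replacing $O_t$ with the orthogonal factor of $A_{k-b,t}$, and similarly for $O_t'$. Note that $O_t$ is the orthogonal factor of $A_{k-b,t}O_{k-b}$. Decompose $A_{k-b,k}$ as in Lemma~\ref{lem:stretch}(b). For an orthogonal $O$, the angle between the exterior products of the first $i$ columns of $A_{k-b,k}O$ and of $\Oc'$, taken up to sign, is at most
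\[
\frac{\sigma_{i+1}/\sigma_i}{|\det(\Oc O)_{i\times i}|}.
\]
For $O=I$ and $O=O_{k-b}$ the reciprocal of the minor is tight. For the same reason $N_i(k-b,k)-(Y^i_k-Y^i_{k-b})$ is tight, so
\[
\log(\sigma_i/\sigma_{i+1})=(2N_i-N_{i-1}-N_{i+1})(k-b,k)=b+o_\Pp(b).
\]
Hence the two flags are close at time $k$ when $b$ is large. They stay close on $[k,k+1]$, since the law of $A_{k,t}$ does not depend on $b$. Thus
\begin{equation}\label{eq:forget}
\sup_{\eps,\,k\ge b}\E|\Delta_k-\Delta_k^b|\to0,\qquad b\to\infty.
\end{equation}

\emph{Step 2: averaging.} By homogeneity, the conditional expectation of $\Delta_k^b$ given the history up to time $k-b$ is a function $\psi_{b,\eps}(R_{k-b})$. Solutions of~\eqref{eq:sde} depend continuously on $\eps$ and the initial point. Therefore $\psi_{b,\eps}$ converges uniformly, as $\eps\to0$, to a continuous function $\psi_b$ with $\psi_b(0)=\Pi$. Along each residue class modulo $b+1$, the variables $\Delta_k^b-\psi_{b,\eps}(R_{k-b})$ are bounded martingale differences. So it remains to average $\psi_b(R_k)$.

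Fix $\gamma>0$ and suppose that both molecules are regular. Then
\[
R_k=A_kR_{k-1}+O(L^C\eps+L|R_{k-1}|^2),\qquad\|A_{j,k}\|\le e^{\lambda_1(k-j)+CL^{2/3}}.
\]
Variation of constants and induction give $|R_k|\le\eps\, e^{\lambda_1k+L^{3/4}}$ for $k\le(1-\gamma)L/\lambda_1$. In this range $\psi_b(R_k)\to\Pi$ uniformly.

At time $\lceil(1+\gamma)L/\lambda_1\rceil+1$, the law of $R$ has density at most $C$ apart from a piece of mass $\eps^{c_0}$, by Lemma~\ref{lem:pair}(a),(c). By the spectral gap, the later time averages of $\psi_b(R_k)$ converge to $\Lambda_b=\int\psi_b\,dr$. Since $L/\lambda_1=s_0t_*$ and $\gamma$ is arbitrary,
\[
t_*^{-1}\sum_{b\le k<st_*}\Delta_k^b\to(s\wedge s_0)\Pi+(s-s_0)_+\Lambda_b\quad\text{in }L^1.
\]
By~\eqref{eq:forget}, $(\Lambda_b)$ is a Cauchy sequence, and the asserted convergence holds with $\Lambda=\lim\Lambda_b$.

\emph{Step 3: properties of $\Lambda$.} Exchanging the molecules shows that $\Lambda$ is symmetric. The quadratic variation of a sum over $j$ molecules gives $\Pi+(j-1)\Lambda\ge0$ for all $j$, so $\Lambda\ge0$.

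Let $z\in\Hh\setminus\{0\}$, $E=O\diag(z)O^T$ and $E'=O'\diag(z)O'^T$. At separation $r$, the quadratic variation of $z\cdot(Z-Z')$ grows at the rate
\[
4\pi^2\sum_wc_w\bigl|P_w(E-e^{2\pi i\,w\cdot r}E')w\bigr|^2.
\]
For a.e.\ $r$ none of the exponentials is real. The sum can then vanish only if every $w$ is an eigenvector of $E$, which is impossible for a nonzero traceless matrix. So the minimum $\omega(r)$ of this rate over $O,O'$ is positive a.e. For $t\ge(1+\gamma)L/\lambda_1$, the law of $\bar X_t'-\bar X_t$ tends to the uniform law in total variation. This follows from Lemma~\ref{lem:pair} and the invariance of the uniform law for the difference process with $\eps=0$. Hence $2z^T(\Pi-\Lambda)z\ge\int\omega\,dr>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $a_1,\dots,a_J\in\R$, not necessarily distinct, and $n_j=\lfloor t_\eps(a_j)\rfloor$. Consider $J$ molecules that are independent given $U$, and mark their quantities by $(j)$. We use the martingale central limit theorem~\cite[Theorem 7.1.4]{EK}: continuous martingales whose covariations converge in probability to a continuous deterministic limit converge to the corresponding Gaussian process. By Lemma~\ref{lem:cov}, the processes $(Z^{(j)}_{st_*}-\lambda st_*)/\sqrt{t_*}$ converge jointly to $W^{\rm f}+W_j^{\rm m}$, where the $W_j^{\rm m}$ are independent copies of $W^{\rm m}$.

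Since $hn_j=dL+a_j\sqrt{t_*}+O(1)$, Lemma~\ref{lem:reduce} and~\eqref{eq:SF} give
\begin{align*}
\E\prod_jD_\eps(n_j)&=\Pp\{S_{n_j}^{(j)}<dL\text{ for all }j\}+o(1)\\
&\to\Pp\{F(W^{\rm f}+W_j^{\rm m})<-a_j\text{ for all }j\}=\E\prod_j\Dc(a_j).
\end{align*}
All variables lie in $[0,1]$, so convergence of moments implies convergence in distribution. The same limits hold with $n_j+1$ in place of $n_j$. By monotonicity we may thus replace $n_j$ by $t_\eps(a_j)$. The sum $W^{\rm f}+W^{\rm m}$ is a Brownian motion with covariance $\Pi$, so $\E\Dc(a)=\Pp\{\Xi<-a\}$.

The path $e(s)=(s-s_0)_+(e_1-e_d)$ lies in the Cameron--Martin space of $W^{\rm m}$, because $\Pi-\Lambda$ is positive definite. Hence $W^{\rm m}=\xi e+W'$, where $\xi$ is a nondegenerate Gaussian variable independent of $W'$. Also $F(z+\xi e)=F(z)+(1-s_0)\xi$. So, given $W^{\rm f}$, the variable $F(W^{\rm f}+W^{\rm m})$ has a positive continuous density, and $\Dc$ is continuous and strictly decreasing. The same argument for $W^{\rm f}$ and the path $(s\wedge s_0)(e_1-e_d)$ represents $\Dc$ as a strictly decreasing random function shifted by an independent nondegenerate Gaussian variable. Therefore $\Dc(a)$ has no atoms.
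\end{proof}

\section{Proof of Lemmas~\ref{lem:step}--\ref{lem:pair}}\label{sec:aux}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We take $k=1$ and write $X_t=\varphi_{0,t}(\tilde X_t)$. The generalized It\^o formula~\cite[Section 3.3]{Ku} gives $d\tilde X=\eps(\nabla\varphi_{0,t}(\tilde X))^{-1}\circ dB$. The columns of this matrix are divergence-free. So, given $U$, the process $\tilde X$ has the generator $\frac{\eps^2}2\Div(b_t\nabla)$, where $b_t=(\nabla\varphi_{0,t}^T\nabla\varphi_{0,t})^{-1}$. Its transition density is continuous and doubly stochastic, and $f_1$ preserves volume. This proves the first claim.

Let $K_1\le L$ and $X_0=y$, and lift everything to $\R^d$. The density $\rho_t(v)$ of $(\tilde X_t-y)/\eps$ solves $\partial_t\rho=\frac12\Div(b_t(y+\eps v)\nabla\rho)$. Let $\rho_t^0$ be the centered Gaussian density with covariance $\int_0^tb_s(y)\,ds$, which lies between $tL^{-C}I$ and $tL^CI$. Duhamel's formula and contraction in $L^1$ give
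\begin{align*}
\|\rho_1-\rho_1^0\|_{L^1}&\le\frac12\int_0^1\bigl\|\Div\bigl((b_t(y+\eps v)-b_t(y))\nabla\rho_t^0\bigr)\bigr\|_{L^1}dt\\
&\le\eps L^C\int_0^1\bigl(\|\nabla\rho_t^0\|_{L^1}+\||v|\nabla^2\rho_t^0\|_{L^1}\bigr)dt\le\eps L^C\int_0^1t^{-1/2}dt.
\end{align*}
The map $v\mapsto(f_1(y+\eps v)-f_1(y))/\eps$ preserves volume, and its inverse is $z\mapsto\nabla f_1(y)^{-1}z+O(\eps L^C|z|^2)$. On the set $\{|\Gamma_1(y)^{-1/2}z|\le L\}$, the image of $\rho_1^0$ is therefore $1+O(\eps L^C)$ times the Gaussian density with covariance $\Gamma_1(y)$. The complement has Gaussian mass $O(e^{-L^2/4})$. Projection to the torus does not increase $L^1$ distances, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stretch}]
(a) This is the classical computation of~\cite{LJ},\cite{BH}. We have $dA_{0,t}=dM_t\,A_{0,t}$, where $M_t=\int_0^t\nabla U(ds,\bar X_s)$. This is a matrix Brownian motion with $d\langle M^{ik},M^{jl}\rangle/dt$ given by~\eqref{eq:iso}. Its law is invariant under orthogonal conjugation, so $\tilde M=\int O^TdM\,O$ has the same law. Since $e^{Y^j}$ is the volume spanned by the first $j$ columns of $A_{0,t}$, It\^o's formula gives
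\[
dY^j=\sum_{i\le j}d\tilde M^{ii}+\frac12\sum_{k\le j<i}d\langle\tilde M^{ik}\rangle-\frac12\sum_{i,k\le j}d\langle\tilde M^{ik},\tilde M^{ki}\rangle.
\]
By~\eqref{eq:iso}, $\langle\tilde M^{ik}\rangle$ has rate $(d+1)/d$ for $i\ne k$. Both $\langle\tilde M^{ik},\tilde M^{ki}\rangle$ and $\langle\tilde M^{ii},\tilde M^{kk}\rangle$ have rate $\delta_{ik}-1/d$. So $Y^j$ has drift $j(d-j)/2=\lambda_1+\dots+\lambda_j$, and (a) follows.

(b) The matrix $A_{k,l}^TA_{k,l}$ is independent of $O_k$, and its law is invariant under orthogonal conjugation. This gives the first claim. The square of a proper upper left minor of a Haar matrix is distributed as a product of beta variables, so it has a finite negative moment. This gives the second.

(c) Condition (R1) holds with probability tending to $1$ because $K_1$ has a second moment, and (R4) holds by Gaussian tail bounds. In the notation of (b),
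\[
N_i(k,l)+\log|\det(\Oc O_k)_{i\times i}|\le Y_l^i-Y_k^i\le N_i(k,l).
\]
A union bound over $i,k,l$ gives (R3) for large $C_0$. Where $p_k>(1+\sqrt\eps)q_k$, we have $p_k\le(1+\eps^{-1/2})(p_k-q_k)$. So on (R1), Lemma~\ref{lem:step} shows that (R2) fails with $\Q$-probability at most $n\sqrt\eps L^C$.

Consider the chain $X_k^*=f_k(X_{k-1}^*)+\eps\Gamma_k(X_{k-1}^*)^{1/2}\xi_k$, $X^*_0=x$, where the $\xi_k$ are independent standard Gaussian vectors. By Lemma~\ref{lem:step}, the laws of $(U,X_0,\dots,X_n)$ and $(U,X_0^*,\dots,X_n^*)$ are $o(1)$ apart in total variation. Along $X^*$ we have $\zeta_k=\xi_k$ for all $k$ with probability tending to $1$. By homogeneity, the sequence $(A_k,\Gamma_k)$ along $X^*$ is independent of $(\xi_k)$. Given this sequence, $\sum A_{k,n}\Gamma_k^{1/2}\xi_k$ is centered Gaussian with covariance $\Sigma_n$. This proves the claim about $\chi_n^2$.

(d) By (R1), replacing each $\Gamma_j$ by $I$ changes $S_{k,l}$ by $O(\log L)$, and one step changes $Z$ by $O(\log L)$. We may also replace $A_{j,l}$ by $O_l^TA_{j,l}O_j$, which is upper triangular with diagonal entries $e^{Z_l^i-Z_j^i}$. By the Cauchy--Binet formula, $\det\sum_jA_{j,l}A_{j,l}^T$ is then the sum of the squares of at most $(dn)^d$ determinants. Each is formed by $d$ columns of these triangular matrices.

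For the lower bound, take the $i$-th column from the matrix whose index $j$ maximizes $Z_l^i-Z_j^i$. The resulting matrix is triangular, and its determinant is $\exp\sum_i\max_j(Z_l^i-Z_j^i)$.

For the upper bound, order the indices of the chosen columns as $j_1\le\dots\le j_d$, and put $j_{d+1}=l$. For unit vectors $u_i$,
\[
\log|A_{j_1,l}u_1\wedge\dots\wedge A_{j_d,l}u_d|\le\sum_{i=1}^dN_i(j_i,j_{i+1}).
\]
By (R3), the right side is at most
\[
\sum_i(Y_{j_{i+1}}^i-Y_{j_i}^i)+C\log L=\sum_i(Z_l^i-Z_{j_i}^i)+C\log L.
\]
This proves the first equality in (d). The second follows from (R4).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:laplace}]
Write $x_k'=x_k+\eps v_k$ with $v_0=v_n=0$, and put
\[
(Hv)_k=\Gamma_k^{-1/2}(v_k-A_kv_{k-1}),\qquad\|v\|=\max_k|v_k|.
\]
We denote by $|\cdot|_2$ the Euclidean norm on $\R^{dn}$. We first prove that
\begin{equation}\label{eq:invert}
\|v\|\le e^{CL^{2/3}}|Hv|_2.
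\end{equation}
For $0<k<n$ we have
\[
v_k=\sum_{j\le k}A_{j,k}\Gamma_j^{1/2}(Hv)_j,\qquad-A_{k,n}v_k=\sum_{j>k}A_{j,n}\Gamma_j^{1/2}(Hv)_j.
\]
Hence $|Hv|_2^2\ge v_k^TJ_kv_k$, where $J_k=\Sigma_{0,k}^{-1}+A_{k,n}^T\Sigma_{k,n}^{-1}A_{k,n}$. Keeping one term in each $\Sigma$ gives
\[
J_k\le\Gamma_k^{-1}+A_{k+1}^T\Gamma_{k+1}^{-1}A_{k+1}\le L^CI.
\]
On the other hand, $\Sigma_{0,n}=A_{k,n}\Sigma_{0,k}A_{k,n}^T+\Sigma_{k,n}$, so by Lemma~\ref{lem:stretch}(d)
\[
\det J_k=e^{2(S_{0,n}-S_{0,k}-S_{k,n})}\ge e^{-CL^{2/3}}.
\]
The smallest eigenvalue of $J_k$ is therefore at least $e^{-CL^{2/3}}$, which proves~\eqref{eq:invert}.

Let $\zeta_k'$ correspond to $\mathbf x'$, and suppose that $\eps\|v\|\le\eps^\eta$. If either $|\zeta_k'|\le L$ or $|\zeta_k+(Hv)_k|\le L$, Taylor's formula for $f_k$ and $\Gamma_k^{1/2}$ gives
\begin{equation}\label{eq:taylor}
\zeta_k'=\zeta_k+(Hv)_k+O\bigl(L^C\eps(\|v\|+\|v\|^2)\bigr).
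\end{equation}
On the support of the integrand of $I_\eta$ we have $|\zeta_k'|\le L$ for all $k$, so $|Hv|_2\le L^C(1+\eps^\eta\|v\|)$. Together with~\eqref{eq:invert}, this yields $\|v\|\le e^{CL^{2/3}}$. The error in~\eqref{eq:taylor} is then $\eps^{1-o(1)}$, and so is the relative change of $\det\Gamma_k$. Since $n\le CL$, on this support
\begin{equation}\label{eq:product}
\prod_kq_k(x_{k-1}',x_k')=(1+o(1))\,e^{-|\zeta+Hv|_2^2/2}\prod_k(2\pi\eps^2)^{-d/2}(\det\Gamma_k)^{-1/2}.
\end{equation}

Integrate the right side, without the factor $1+o(1)$, against $\eps^{d(n-1)}dv$ over all of $\R^{d(n-1)}$. The result is $\eps^{-d}$ times the density at $0$ of $\sum_kA_{k,n}\Gamma_k^{1/2}(\xi_k-\zeta_k)$, with independent standard Gaussian $\xi_k$. This is exactly $\Gc_n$, and the upper bound follows.

After normalization, the same integrand makes $\zeta+Hv$ a standard Gaussian vector conditioned on the affine space $\zeta+\mathop{\rm Range}H$. This space has dimension $d(n-1)$, and its squared distance from the origin is $\chi_n^2$. If $\chi_n^2\le L$, the set $\{|\zeta+Hv|_2\le L/2\}$ therefore carries a fraction $1-o(1)$ of the integral. On this set $\|v\|\le e^{CL^{2/3}}$ by~\eqref{eq:invert}, so $\eps\|v\|\le\eps^\eta$, and $|\zeta_k'|\le L$ by~\eqref{eq:taylor}. Thus~\eqref{eq:product} applies there and gives the lower bound.
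\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
The matrix $\Cc(0)-\Cc(r)=\sum c_wP_w(1-\cos2\pi w\cdot r)$ is positive definite for $r\ne0$, since the vectors $w$ with $w\cdot r\notin\Z$ do not lie on one line. By~\eqref{eq:iso},
\begin{equation}\label{eq:local}
\Cc(0)-\Cc(r)=\frac1{2d}\bigl((d+1)|r|^2I-2rr^T\bigr)+O(|r|^4).
\end{equation}
So the coefficient matrix of $\Lc$ is comparable to $(|r|+\eps)^2I$.

(a) As a function of $(t,r)$, $g_t(r,r')$ solves $\partial_tg=\Lc g$ and has integral $1$ in $r$. After rescaling the ball of radius $c(|r|+\eps)$ around $r$ to unit size, the equation is uniformly parabolic and in divergence form. A nonnegative solution of such an equation is bounded at the top center of a cylinder by a constant times its average over the cylinder~\cite{Mo}. Hence $g_t(r,r')\le C(|r|+\eps)^{-d}$ for $t\ge1$.

(b) We use a weighted Poincar\'e inequality, as was done for rough fields in~\cite{Ro}. For compactly supported $u$ on $\R^d$, the identity $d\int u^2=-2\int u\,r\cdot\nabla u$ gives $\|u\|_{L^2}\le\frac2d\||r|\nabla u\|_{L^2}$. For a function on $\T^d$, subtract its mean over $\{|r|>1/4\}$. Apply the ordinary Poincar\'e inequality on that set and the inequality above to a cutoff near $0$. This gives $\mathop{\rm Var}u\le C\int|r|^2|\nabla u|^2$, and hence a uniform spectral gap. Therefore
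\[
|g_t(r,r')-1|\le e^{-c(t-2)}\|g_1(r,\cdot)\|_{L^2}\|g_1(r',\cdot)\|_{L^2},
\]
and $\|g_1(r,\cdot)\|_{L^2}^2\le C|r|^{-d}$ by (a).

(c) Following~\cite{BS}, we use a small negative power of the distance as a Lyapunov function. Choose $p\in(0,1/2]$ with $(1-p)(1+\gamma)>1$, and put $\varrho^2=|r|^2+\eps^2/(d-1)$. Let $V$ be a smooth function equal to $\varrho^{-p}$ for $|r|\le1/4$. Elsewhere, let $V$, $1/V$ and the derivatives of $V$ be bounded uniformly in $\eps$. For $|r|\le1/4$, \eqref{eq:local} and $|r|\le\varrho$ give
\[
\Lc V\le-pV\varrho^{-2}\bigl(\lambda_1(1-p/d)|r|^2+(d-2-p)\eps^2-C|r|^4\bigr).
\]
Since $d-2-p\ge1/2=\lambda_1/(d-1)$, we obtain $\Lc V\le-p\lambda_1(1-p/d)V+C$ on $\T^d$. If $\delta$ is small and $|R_0|<\delta$, it follows that
\[
\E V(R_1)\le e^{-p\lambda_1(1-p/d)}V(R_0)+C\le e^{-p\lambda_1(1-p)}V(R_0).
\]
Iterating from $R_0=0$, we find
\[
\Pp\{\max_{k\le j}|R_k|<\delta\}\le C\eps^{-p}e^{-p\lambda_1(1-p)j}.
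\]
For $j=\lfloor(1+\gamma)L/\lambda_1\rfloor$ the right side is at most a positive power of $\eps$, by the choice of $p$.
\end{proof}

\end{document}
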